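# A global limiting absorption principle for hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the adjacency operator of every regular tiling of the hyperbolic plane has purely absolutely continuous spectrum, consisting of finitely many bands. The same holds in any constant magnetic field. The weighted resolvent is bounded uniformly in the energy and the flux. More generally, a self-adjoint finite-range operator that is periodic under a cocompact Fuchsian group has no singular continuous spectrum, and it satisfies a limiting absorption principle outside a finite set of energies.

## 1. Introduction

### Previous results

Periodic finite-range operators have no singular continuous spectrum on $\mathbb Z^d$, by Bloch theory. The same is true of periodic Jacobi matrices on trees, because their Green functions are algebraic [ABS]. Neither tool is available for tilings of the hyperbolic plane. There the spectral type has remained open even for the adjacency operator; see [KLW, §3.2] and [Na]. The best results known to us are the following.

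- Regular hyperbolic tilings have no finitely supported eigenfunctions [KLPS]. Nachmias [Na] recently proved that they have no $\ell^2$ eigenfunctions.
- Bordenave [Bo] proved the bound $\mu(I)=O(1/\log(1/|I|))$ for the spectral measure of the standard Cayley graphs of surface groups. It extends to all regular tilings [Na], but does not exclude singular continuous spectrum. The lack of methods for proving absolute continuity is stressed in [Bo].
- Gouëzel and Lalley [GL] determined the singularity of the Green function of symmetric random walks at the top of the spectrum.
- Becker and Oltman [BO] obtained absolutely continuous spectrum on certain sets of energies for the Anderson model on the $\{4,5\}$ tiling. Their proof averages over the disorder.
- Mosseri and Vidal [MV] found numerically that the density of states of $\{p,3\}$ tilings has no van Hove singularities.
- Carey, Hannabuss, Mathai and McCann [CHMM] showed that rational magnetic flux gives finitely many gaps. They raised the hyperbolic "ten martini" problem: does irrational flux produce spectrum of Cantor type?

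### New results

Let $\mathbb D$ be the Poincaré disc of curvature $-1$, and let $\Gamma$ be a discrete cocompact group of orientation-preserving isometries. Let $X$ be a set on which $\Gamma$ acts with finitely many orbits, equipped with an equivariant map $X\to\mathbb D$. Write $d(x,y)$ for the hyperbolic distance between the images of $x$ and $y$, and $|x|$ for the distance to $0$. Put $\langle x\rangle=1+|x|$, and let $\langle Q\rangle$ be multiplication by $\langle x\rangle$.

Fix a projective unitary representation of $\Gamma$ on $\ell^2(X)$ of the form $U_\gamma\delta_x=c(\gamma,x)\delta_{\gamma x}$. The nonmagnetic case is $c\equiv1$. A kernel $T$ is *periodic* if
$$T(\gamma x,\gamma y)=c(\gamma,x)\,T(x,y)\,\overline{c(\gamma,y)}.$$
It has *finite range* if $T(x,y)=0$ for $d(x,y)>r_0$, for some $r_0$.

**Theorem 1.** *Let $H$ be a periodic self-adjoint operator of finite range, and let $G(z)=(H-z)^{-1}$. There is a finite set $\mathcal T\subset\mathbb R$ with the following properties.*

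*(a) For all $s>3/2$ and $\varepsilon>0$,*
$$\sup\big\{\|\langle Q\rangle^{-s}G(z)\langle Q\rangle^{-s}\| : z\notin\mathbb R,\ \operatorname{dist}(z,\mathcal T)\ge\varepsilon\big\}<\infty .$$

*(b) $H$ has no singular continuous spectrum, and all its eigenvalues lie in $\mathcal T$.*

*(c) For each $E\in\mathbb R\setminus\mathcal T$ there is an integer $k\ge1$ such that every entry of $G(z)$ is a convergent power series in $(z-E)^{1/k}$, for $z$ near $E$ with $\operatorname{Im}z>0$. The spectrum meets each compact interval disjoint from $\mathcal T$ in finitely many intervals.*

The set $\mathcal T$ is needed in general, since some semiregular tilings have eigenvalues [Na].

Now let $X$ be the vertex set of the regular tiling $\{p,q\}$, with $q$ regular $p$-gons at each vertex and $1/p+1/q<1/2$. Choose a real antisymmetric function $\mathsf a$ on oriented edges whose sum around each counterclockwise face is $1$. The *Harper operator* with flux $\theta$ is given by $H_\theta(x,y)=e^{i\theta\mathsf a(x,y)}$ for adjacent $x,y$, and $H_\theta(x,y)=0$ otherwise. Thus $H_0$ is the adjacency operator.

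Let $\Gamma$ be the group of orientation-preserving symmetries of the tiling. The function $\mathsf a(\gamma x,\gamma y)-\mathsf a(x,y)$ has zero circulation. Hence it equals $\varphi_\gamma(x)-\varphi_\gamma(y)$, with $\varphi_\gamma$ unique up to a constant. So $H_\theta$ is periodic, with $c(\gamma,x)=e^{i\theta\varphi_\gamma(x)}$. Replacing $\theta$ by $\theta+2\pi$ conjugates $H_\theta$ by a diagonal unitary.

**Theorem 2.** *For every regular hyperbolic tiling and every $s>3/2$,*
$$\sup_{\theta\in\mathbb R}\ \sup_{z\notin\mathbb R}\ \|\langle Q\rangle^{-s}(H_\theta-z)^{-1}\langle Q\rangle^{-s}\|<\infty .$$
*For every $\theta$, the spectrum of $H_\theta$ is purely absolutely continuous and is a finite union of intervals. The density of states is continuous, real analytic outside a finite set, and bounded by a constant depending only on $p,q$.*

**Corollary 3.** *Every non-scalar self-adjoint element of the group algebra of a closed orientable surface group of genus at least $2$ has purely absolutely continuous spectrum in the regular representation. In particular this holds for all its locally finite Cayley graphs.*

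Theorem 2 answers the ten martini problem negatively for the Harper operator, and Theorem 1 excludes Cantor spectrum for all finite-range periodic operators. For general $H$ we do not exclude that gaps accumulate at the finitely many points of $\mathcal T$.

### Method

Our starting point is the global limiting absorption principle for massless Dirac operators of Carey, Gesztesy, Kaad, Levitina, Nichols, Potapov and Sukochev [CGK], which builds on [IM]. Its key idea is that a commutator which is merely nondegenerate, with no Mourre lower bound, still controls the resolvent at every energy when it is combined with a weighted inequality. In [CGK] that inequality is Kato's.

Here Haagerup's inequality replaces Kato's, and the conjugate operators are bounded functions with exponentially decaying gradient. Their commutators with $H$ are compact and have no sign. Nondegeneracy now means that they cannot all vanish on a generalized eigenstate.

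Sections 2–3 show that blow-up of the resolvent produces a state on which they all vanish. Arguing by contradiction in this way is in the spirit of [GJ]. Section 4 contains the main step: the current of such a state has an operator-valued stream function *of bounded rank*. This is impossible on a regular tiling (Section 5), and in general it can happen at only finitely many energies (Section 6). Section 7 uses the same commutator to continue the Green function analytically.

**Notation.** Inner products are linear in the second variable, and $\|\cdot\|_2$ is the Hilbert–Schmidt norm. We put $|\gamma|=d(0,\gamma0)$ and $B_n=\{x:|x|\le n\}$, so $\#B_n\le Ce^n$. We fix orbit representatives $X_0=\{x_1,\dots,x_m\}$ and write
$$[T]=\|T\mathbf 1_{X_0}\|_2 .$$
Graph distances in locally finite connected graphs with a proper cocompact $\Gamma$-action are comparable to hyperbolic distances, up to additive constants. We use this without comment.

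## 2. A weighted inequality

Fix $s>3/2$. Haagerup's inequality for hyperbolic groups [Jo, dlH, OR] states that $\|\lambda(a)\|\le C(1+n)\|a\|_{\ell^2}$ whenever $a$ is supported on the word sphere of radius $n$. Here $\lambda$ is the regular representation. Summing over spheres gives
$$\|\lambda(a)\|\le C\,\|(1+|\cdot|)^s a\|_{\ell^2(\Gamma)} .$$
The same bound holds for the permutation representation on $\ell^2(X)$. Indeed, stabilizers are finite, so this representation embeds in a multiple of $\lambda$.

Let $K$ be a kernel whose modulus is $\Gamma$-invariant. Since
$$|K\xi(x)|\le\sum_k\sum_\gamma|\xi(\gamma x_k)|\,|K(\gamma^{-1}x,x_k)|,$$
we obtain
$$\|K\langle Q\rangle^{-s}\|\le C[K]. \tag{1}$$
Also $[K^*]\le C[K]$, because both squares are comparable to $\sum_{k,l,\gamma}|K(\gamma x_l,x_k)|^2$.

For $0<\tau\le1$ let $W_\tau$ be multiplication by $(1+\tau|x|)^{-s}$, and put $W=W_1=\langle Q\rangle^{-s}$. Then $W\le W_\tau\le\tau^{-s}W$.

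**Lemma 4.** *For every bounded periodic $T$,*
$$\|WTW\|\le C[WT],\qquad \|W_\tau T\langle Q\rangle^{-2s}\|\le C[W_\tau T].$$
*The constant is independent of $T$, $\tau$ and the phases $c$.*

*Proof.* The kernel $K_\tau(x,y)=(1+\tau d(x,y))^{-s}|T(x,y)|$ is invariant, and $[K_\tau]\le C[W_\tau T]$. Since $1+d(x,y)\le2\max(\langle x\rangle,\langle y\rangle)$,
$$|(WTW)(x,y)|\le 2^sK_1(x,y)\big(\langle x\rangle^{-s}+\langle y\rangle^{-s}\big).$$
Since $1+\tau d(x,y)\le(1+\tau|x|)\langle y\rangle$,
$$|(W_\tau T\langle Q\rangle^{-2s})(x,y)|\le K_\tau(x,y)\langle y\rangle^{-s}.$$
Now apply (1) to $K_1$, $K_1^*$ and $K_\tau$. ∎

## 3. The commutator and critical states

Call $f:X\to\mathbb C$ *admissible* if it is bounded and there are $C,c_0>0$ such that $|f(x)-f(y)|\le Ce^{-c_0|x|}$ whenever $d(x,y)\le r_0$. The commutator $[H,f]$ has kernel $H(x,y)(f(y)-f(x))$.

**Definition.** A *critical state* at $E\in\mathbb R$ consists of a Hilbert space $\mathcal K\ne0$, unitaries $\pi_\gamma$ on $\mathcal K$, and a linear map $\Phi:C_c(X)\to\mathcal K$ with dense range. With $u(x)=\Phi\delta_x$, we require:

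- **(S1)** $\pi_\gamma\Phi=\Phi U_\gamma$ for all $\gamma\in\Gamma$.
- **(S2)** $\Phi(H-E)=0$.
- **(S3)** There are $\kappa,C$ such that $\sum_x\langle x\rangle^{-\kappa}|\langle u(x),a\rangle|^2\le C\|a\|^2$ for all $a\in\mathcal K$.
- **(S4)** For all admissible $f$ and all $a,b\in\mathcal K$,
$$\sum_{x,y}(f(y)-f(x))\,H(x,y)\,\langle a,u(x)\rangle\langle u(y),b\rangle=0 .$$

By (S3), the series in (S4) converges absolutely and is continuous in $a,b$. By (S1), $\pi$ is a projective representation satisfying the same relations as $U$.

**Proposition 5.** *If $z_n\notin\mathbb R$, $z_n\to E$ and $M_n:=\|WG(z_n)W\|\to\infty$, then there is a critical state at $E$.*

*Proof.* Put $G_n=G(z_n)$ and $\tau_n=M_n^{-1/(4s)}$, and define
$$N_n=[W_{\tau_n}G_n],\qquad \Phi_n=N_n^{-1}W_{\tau_n}G_n .$$
Lemma 4 gives
$$N_n\ge M_n/C,\qquad [\Phi_n]=1,\qquad \|\Phi_n\langle Q\rangle^{-2s}\|\le C. \tag{2}$$
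Pass to a subsequence along which $\langle\Phi_n\delta_x,\Phi_n\delta_y\rangle$ converges for all $x,y$. The limit is a positive semidefinite kernel. It therefore equals $\langle u(x),u(y)\rangle$ for vectors $u(x)$ spanning a dense subspace of a Hilbert space $\mathcal K$. This defines $\Phi$, and $\|\Phi\xi\|=\lim\|\Phi_n\xi\|$ for $\xi\in C_c(X)$.

By (2), $\mathcal K\neq0$ and (S3) holds with $\kappa=4s$. Property (S2) follows from $\Phi_n(H-z_n)=N_n^{-1}W_{\tau_n}\to0$.

The operator $G_n$ commutes with $U_\gamma$. The ratio $W_{\tau_n}(\gamma x)/W_{\tau_n}(x)$ tends to $1$ uniformly in $x$, because $\tau_n\to0$. Hence $\|\Phi U_\gamma\xi\|=\|\Phi\xi\|$, and (S1) defines unitaries $\pi_\gamma$.

For (S4) we use the identity
$$G_n[H,f]G_n^*=fG_n^*-G_nf+2i(\operatorname{Im}z_n)\,G_nfG_n^* .$$
The resolvent identity gives $|\operatorname{Im}z_n|\,\|G_n^*W_{\tau_n}\|^2\le\|W_{\tau_n}G_nW_{\tau_n}\|$. The right side is at most $\tau_n^{-2s}M_n=M_n^{3/2}$. Therefore
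$$\|\Phi_n[H,f]\Phi_n^*\|\le4\|f\|_\infty M_n^{3/2}N_n^{-2}\longrightarrow0. \tag{3}$$
For $\xi\in C_c(X)$, the vectors $\langle Q\rangle^{-2s}\Phi_n^*\Phi_n\xi$ are bounded in $\ell^2(X)$. They converge pointwise, hence weakly, to $x\mapsto\langle x\rangle^{-2s}\langle u(x),\Phi\xi\rangle$. The operator $\langle Q\rangle^{2s}[H,f]\langle Q\rangle^{2s}$ is compact, since it has finite range and its entries tend to zero at infinity.

So $\langle\Phi_n\xi,\Phi_n[H,f]\Phi_n^*\Phi_n\xi'\rangle$ converges to the sum in (S4) with $a=\Phi\xi$ and $b=\Phi\xi'$. By (3) this sum is zero. Density gives (S4). ∎

**Remark 6.** The proof also applies to $G_n=(H_{\theta_n}-z_n)^{-1}$ with $\theta_n\to\theta$, and then gives a critical state for $H_\theta$. The constants in (2) and (3) do not depend on the flux. The operators $H_{\theta_n}$ and the corresponding $U_\gamma$ converge entrywise, with fixed supports. Finally, $\langle Q\rangle^{2s}[H_{\theta_n},f]\langle Q\rangle^{2s}$ converges in norm.

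## 4. The stream function has bounded rank

We work in either of two settings. Each has a $\Gamma$-invariant decomposition of $\mathbb D$ into $p$-gons and an equivariant map from $X$ to its vertices. Each also has an equivariant choice of edge paths $\omega_{xy}$ from $x$ to $y$, for $H(x,y)\ne0$, with $\omega_{yx}$ the reverse of $\omega_{xy}$.

**Setting A.** The group $\Gamma$ is torsion-free and $H$ is as in Theorem 1. Then $\Gamma=\langle g_1,\dots,g_{2h}\mid R\rangle$ is a surface group, acting freely on $X$. Lift the standard cell structure of $\mathbb D/\Gamma$. This gives a decomposition into $4h$-gons whose edges form the Cayley graph. Send $\gamma x_k$ to the vertex $\gamma$.

Choose a word $w(\gamma)$ representing each $\gamma$, with $w(1)$ empty and $w(\gamma^{-1})=w(\gamma)^{-1}$. This is possible because $\Gamma$ has no involutions. Let $[w]$ be the path from $1$ spelled by $w$. For $y=\gamma x_k$ and $x=\gamma\gamma'x_l$, put $\omega_{yx}=\gamma[w(\gamma')]$.

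**Setting B.** The decomposition is the regular tiling $\{p,q\}$, $\Gamma$ is its full orientation-preserving symmetry group, $H=H_\theta$, and $\omega_{xy}$ is the edge from $x$ to $y$.

In both settings $\Gamma$ is transitive on faces. Fix a face $F_0$. Let $e^+$ and $e^-$ be the faces to the left and right of an oriented edge $e$.

A *flow* is an antisymmetric function on oriented edges. We regard a path as an integer-valued flow. We pair flows by $(\beta,J)=\sum\beta(e)J(e)$, summed over unoriented edges. For a function $\eta$ on faces and a flow $J$, put
$$\nabla^\perp\eta(e)=\eta(e^+)-\eta(e^-),\qquad \operatorname{curl}J(F)=\sum_{e^+=F}J(e).$$
These two operators are transposes of each other, and $\operatorname{curl}\nabla^\perp=p(1-P)$, where $P$ is the transition operator of simple random walk on the dual graph. That graph is quasi-isometric to $\mathbb D$, hence nonamenable. So $\rho:=\|P\|_{\ell^2\to\ell^2}<1$ [Wo, §§4, 10].

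Fix a critical state. Its *current* is the operator-valued flow
$$J(e)=i\sum_{x,y}\omega_{xy}(e)\,H(x,y)\,|u(x)\rangle\langle u(y)| . \tag{4}$$
Each $J(e)$ is self-adjoint, and $J(\gamma e)=\pi_\gamma J(e)\pi_\gamma^*$. The sum has boundedly many terms, so $\operatorname{rank}J(e)\le r$, with $r$ independent of $e$, $E$ and the state.

Let $\mathcal E$ be the space of maps $T$ from faces to Hilbert–Schmidt operators on $\mathcal K$ such that $T(\gamma F)=\pi_\gamma T(F)\pi_\gamma^*$. It is a Hilbert space with norm $\|T\|=\|T(F_0)\|_2$, and $P$ acts on it.

The boundary of $F_0$ meets every $\Gamma$-orbit of oriented edges equally often. The sum of an invariant function over this boundary is therefore unchanged when all the edges are reversed. It follows that $P$ is self-adjoint on $\mathcal E$ and that
$$\langle T,(1-P)T\rangle=\frac1{2p}\sum_{e^+=F_0}\|\nabla^\perp T(e)\|_2^2. \tag{5}$$

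**Lemma 7.** *The norm of $P$ on $\mathcal E$ is at most $\rho$. In particular, $\mathcal K$ has no nonzero finite-dimensional $\pi$-invariant subspace.*

*Proof.* We follow the argument of [CHH]. Consider those $T\in\mathcal E$ for which $T(F_0)$ is a finite linear combination of operators $|u(x)\rangle\langle u(y)|$. They are dense, as one sees by averaging over the finite stabilizer of $F_0$.

By (S3) and Cauchy–Schwarz, $\sum_{|\gamma|\le n}|\langle a,u(\gamma x)\rangle\langle u(\gamma y),b\rangle|$ grows at most polynomially in $n$. Moreover $P^n(F_0,F)\le\rho^n$, and $P^n(F_0,F)=0$ if $F$ is more than $n$ steps from $F_0$. Hence, for such $T$,
$$|\langle T,P^nT\rangle|\le\sum_FP^n(F_0,F)\,|\operatorname{Tr}(T(F_0)^*T(F))|\le C\rho^n(1+n)^{\kappa}.$$
So the spectral measure of $T$ is supported in $[-\rho,\rho]$. This proves the first claim. The projection onto a finite-dimensional invariant subspace is a constant element of $\mathcal E$. It is fixed by $P$, so it is zero. ∎

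**Proposition 8.** *There is $\eta\in\mathcal E$, with self-adjoint values, such that*
$$J=\nabla^\perp\eta,\qquad \operatorname{rank}\eta(F)\le\frac r{2(1-\rho)} .$$

*Proof.* Put $\eta=p^{-1}\sum_{n\ge0}P^n\operatorname{curl}J$. The series converges in $\mathcal E$ by Lemma 7, and its terms have self-adjoint values.

*Step 1: $J=\nabla^\perp\eta$.* Let $\chi$ be the unit flow along an edge $e_0$, and define the scalar flow
$$\beta=\chi-p^{-1}\sum_{n\ge0}\nabla^\perp P^n\operatorname{curl}\chi .$$
The $n$th term is bounded by $C\rho^n$ and supported within distance $C(n+1)$ of $e_0$. Thus $\beta$ decays exponentially. Also $\operatorname{curl}\beta=0$.

Since $\mathbb D$ is simply connected, $\beta$ is the gradient of a function $f$ on the vertices. Summing along graph geodesics from $e_0$ shows that $f$ is bounded. Its pullback to $X$ is therefore admissible, and $f(y)-f(x)=(\beta,\omega_{xy})$.

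Write $J_{ab}(e)=\langle a,J(e)b\rangle$. Property (S4) gives
$$0=(\beta,J_{ab})=J_{ab}(e_0)-p^{-1}\sum_{n\ge0}\big(\nabla^\perp P^n\operatorname{curl}J_{ab}\big)(e_0)=\langle a,(J-\nabla^\perp\eta)(e_0)\,b\rangle .$$
The rearrangements are absolutely convergent, because by (S3) the sum of $|J_{ab}|$ over a ball grows at most polynomially in the radius.

*Step 2: the rank bound.* For $\varepsilon>0$ define $T_\varepsilon\in\mathcal E$ by
$$T_\varepsilon(F)=\eta(F)\,(\eta(F)+i\varepsilon)^{-1}.$$
The operator $2T_\varepsilon(F)-1$ is unitary, so $\|\nabla^\perp T_\varepsilon(e)\|\le1$. By the resolvent identity and Step 1,
$$\nabla^\perp T_\varepsilon(e)=i\varepsilon\,(\eta(e^-)+i\varepsilon)^{-1}J(e)\,(\eta(e^+)+i\varepsilon)^{-1},$$
which has rank at most $r$. Hence $\|\nabla^\perp T_\varepsilon(e)\|_2^2\le r$.

Let $\lambda_j$ be the nonzero eigenvalues of $\eta(F_0)$, counted with multiplicity. Then (5) and Lemma 7 give
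$$\sum_j\frac{\lambda_j^2}{\lambda_j^2+\varepsilon^2}=\|T_\varepsilon\|^2\le\frac r{2(1-\rho)} .$$
Let $\varepsilon\to0$. ∎

## 5. Regular tilings have no critical states

We need a standard rank inequality.

**Lemma 9.** *Let $A,B$ be self-adjoint operators of the same finite rank $d$, and let $\dim(\operatorname{ran}A+\operatorname{ran}B)=d+k$. Then $\operatorname{rank}(A-B)\ge2k$.*

*Proof.* Let $\iota$ be the sum map on $\operatorname{ran}A\oplus\operatorname{ran}B$. This space has dimension $2d$, and $\iota$ has rank $d+k$. We have $A-B=\iota\,(A\oplus(-B))\,\iota^*$, and the middle factor is invertible. Sylvester's inequality gives rank at least $2(d+k)-2d$. ∎

**Proposition 10.** *In Setting B there is no critical state, at any energy.*

*Proof.* Suppose there is one. Take $\eta$ from Proposition 8, and put
$$V(F)=\operatorname{ran}\eta(F),\qquad L(e)=V(e^+)+V(e^-).$$
The group $\Gamma$ is transitive on oriented edges. So $\dim V(F)=d$ and $\dim L(e)=d+k$ are constant, and all $u(x)$ are nonzero.

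For the edge $e$ from $x$ to $y$, formula (4) reads
$$\eta(e^+)-\eta(e^-)=J(e)=iH(x,y)|u(x)\rangle\langle u(y)|-iH(y,x)|u(y)\rangle\langle u(x)| .$$
This operator has rank at most $2$, with equality exactly when $u(x)$ and $u(y)$ are linearly independent. By Lemma 9, $k\le1$.

*Case $k=0$.* All the spaces $V(F)$ coincide, so they form an invariant subspace. By Lemma 7 it is zero, and thus $J=0$. Hence $u(x)$ and $u(y)$ are proportional whenever $x,y$ are adjacent. So $\dim\mathcal K=1$, contradicting Lemma 7.

*Case $k=1$.* By Lemma 9, $J(e)$ has rank $2$. Hence
$$\operatorname{span}\{u(x),u(y)\}=\operatorname{ran}J(e)\subset L(e).$$
The pairs $(x,F)$ with $x$ a vertex of $F$ correspond bijectively to oriented edges, so $\Gamma$ is transitive on them. Therefore $u(x)\in V(F)$ holds either for all such pairs or for none.

If it holds for all, then $\operatorname{ran}J(e)\subset V(e^+)$. This gives $V(e^-)\subset V(e^+)$, contrary to $k=1$.

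If it holds for none, then $L(e)=V(F)+\mathbb Cu(x)$ for either face $F$ and either endpoint $x$ of $e$. So two consecutive sides of a face have the same space $L$. Going around each vertex and using connectedness, we find that $L(e)$ is independent of $e$. It is then a nonzero finite-dimensional invariant subspace, contradicting Lemma 7. ∎

## 6. There are finitely many critical energies

**Proposition 11.** *In Setting A, the set $\mathcal T$ of energies admitting a critical state is finite.*

*Proof.* We interpret $J=\nabla^\perp\eta$ as a Lagrange multiplier equation, reduce it to a fixed finite dimension, and show that it has finitely many critical values.

*Step 1: the Lagrange equation.* Let $\mathbb F$ be the free group on $g_1,\dots,g_{2h}$. Extend $U_{g_j}$ and $\pi_{g_j}$ to unitary representations of $\mathbb F$. Then $U_R=\zeta I$ and $\pi_R=\zeta I$ for a fixed $\zeta$ with $|\zeta|=1$.

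For each chosen word $w=w(\gamma)$, define an $m\times m$ matrix by $A_w(k,l)=\langle U_w\delta_{x_l},H\delta_{x_k}\rangle$. It vanishes outside a finite symmetric set $\mathcal W$ of words, and $A_{w^{-1}}=A_w^*$. So for every unitary representation $\sigma$ of $\mathbb F$, the operator
$$\widehat H(\sigma)=\sum_{w\in\mathcal W}A_w\otimes\sigma_w$$
is self-adjoint. Put $v_k=u(x_k)$ and $v=(v_1,\dots,v_m)\neq0$. Since $H\delta_{x_k}=\sum_{w,l}A_w(k,l)U_w\delta_{x_l}$, (S2) gives $\widehat H(\pi)v=Ev$.

Given bounded operators $b_1,\dots,b_{2h}$, define $b_\sigma(w)$ by
$$b_\sigma(g_j)=b_j,\qquad b_\sigma(ww')=b_\sigma(w)+\sigma_wb_\sigma(w')\sigma_w^{-1}.$$
Thus $b_\sigma(w)$ is a sum of terms $\pm\sigma_gb_j\sigma_g^{-1}$, one for each edge of $[w]$, where $g$ is a prefix of $w$.

For a word $w$ and a finite-rank operator $T$, let $[w]\otimes T$ be the flow $\sum_\gamma(\gamma[w])\,\pi_\gamma T\pi_\gamma^*$. Let $e_j$ be the edge from $1$ to $g_j$. Cyclicity of the trace gives
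$$\sum_j\operatorname{Tr}\big(b_j\,([w]\otimes T)(e_j)\big)=\operatorname{Tr}\big(b_\pi(w)T\big). \tag{6}$$
We may assume that $[R]$ is the counterclockwise boundary of $F_0$. Put $Y=\eta(F_0)$. Then
$$\nabla^\perp\eta=[R]\otimes Y,\qquad J=-i\sum_{w,k,l}[w]\otimes\big(A_w(k,l)\,|\pi_wv_l\rangle\langle v_k|\big).$$
Apply (6) to $J=\nabla^\perp\eta$. We find that $\sigma=\pi$ solves the system
$$\begin{gathered}
v\neq0,\qquad \widehat H(\sigma)v=Ev,\qquad Y=Y^*,\qquad \sigma_RY=\zeta Y,\\
\Big\langle v,\sum_{w\in\mathcal W}\big(A_w\otimes b_\sigma(w)\sigma_w\big)v\Big\rangle=i\operatorname{Tr}\big(b_\sigma(R)Y\big)\quad\text{for all }b_1,\dots,b_{2h}.
\end{gathered} \tag{7}$$

*Step 2: reduction to finite dimension.* Let $\ell$ bound the lengths of the words in $\mathcal W\cup\{R\}$. Let $L_0$ be the span of $v_1,\dots,v_m$ and $\operatorname{ran}Y$. Let $L$ be the sum of the spaces $\pi_gL_0$ over words $g$ of length at most $\ell$. By Proposition 8, $\dim L\le N$, with $N$ independent of $E$ and of the state.

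The restriction of $\pi_{g_j}$ to $L\cap\pi_{g_j}^{-1}L$ is an isometry into $L$. Extend it to a unitary $\sigma_{g_j}$ of $L$. By induction on length, $\sigma_g=\pi_g$ on $L_0$ for all words $g$ of length at most $\ell$.

Expand $Y$ in its eigenvectors. Every term in the last equation of (7) is then a multiple of $\langle\sigma_ga,b_j\sigma_{g'}a'\rangle$, with $a,a'\in L_0$ and $g,g'$ of length at most $\ell$. The other equations also involve only such words acting on $L_0$. So (7) holds for $\sigma$ on $L$. After adding a trivial summand, we may take $L=\mathbb C^N$.

Hence $\mathcal T$ is contained in the set of values of $E$ on the semialgebraic set
$$Z=\big\{(E,\sigma,v,Y)\in\mathbb R\times U(N)^{2h}\times(\mathbb C^N)^m\times M_N(\mathbb C):\ (7)\text{ holds}\big\}.$$

*Step 3: $E$ takes finitely many values on $Z$.* A semialgebraic set is a finite union of connected smooth submanifolds [BCR, §2.9]. It therefore suffices to show that $\dot E=0$ along every smooth curve in $Z$.

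Take $b_j=\dot\sigma_{g_j}\sigma_{g_j}^{-1}$, so that $\dot\sigma_w=b_\sigma(w)\sigma_w$. Differentiate the eigenvalue equation and pair with $v$. By (7),
$$\dot E\,\|v\|^2=i\operatorname{Tr}(\dot\sigma_R\sigma_R^{-1}Y)=i\bar\zeta\operatorname{Tr}(\dot\sigma_RY).$$
Differentiating $(\sigma_R-\zeta)Y=0$ gives $\dot\sigma_RY=-(\sigma_R-\zeta)\dot Y$.

At a given point of the curve, let $\Pi$ be the orthogonal projection onto $\operatorname{ran}Y$. Then $Y=Y\Pi$ and $(\sigma_R-\zeta)\Pi=0$. Since $\sigma_R$ is unitary, also $\Pi(\sigma_R-\zeta)=0$. Therefore
$$\operatorname{Tr}(\dot\sigma_RY)=\operatorname{Tr}(\Pi\dot\sigma_RY)=-\operatorname{Tr}\big(\Pi(\sigma_R-\zeta)\dot Y\big)=0 .\qquad∎$$

## 7. Analytic continuation of the Green function

**Proposition 12.** *Let $H$ be as in Theorem 1 and let $E\in\mathbb R$. Suppose $\|WG(z)W\|$ is bounded for $z$ near $E$ in the upper half-plane $\mathbb C_+$. Then, for some $k\ge1$, all entries of $G(z)$ are convergent power series in $(z-E)^{1/k}$ on an upper half-disc centred at $E$.*

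*Proof.* By Selberg's lemma we may pass to a torsion-free subgroup of finite index. Then $X=\Gamma\times\{1,\dots,m\}$. We place the site $(\gamma,l)$ at the point $\gamma0$, which changes distances by a bounded amount.

We view kernels as $\Gamma\times\Gamma$ arrays of $m\times m$ blocks. A periodic kernel is specified by choosing one block freely in each $\Gamma$-orbit of pairs. For $\alpha>0$, let $\mathfrak B_\alpha$ be the Banach space of periodic kernels with
$$\|T\|_{\mathfrak B_\alpha}=\sup_{n\ge0}e^{-\alpha n}[\mathbf 1_{B_n}T]<\infty .$$
The adjoint preserves this norm, and left multiplication by $H$ is bounded. The inclusion $\mathfrak B_\alpha\subset\mathfrak B_{\alpha'}$ is compact for $\alpha<\alpha'$. Applying (1) to $T$ truncated to $d(x,y)\le n+j$ gives
$$\|\mathbf 1_{B_n}T\mathbf 1_{B_j}\|\le C(1+j)^se^{\alpha(n+j)}\|T\|_{\mathfrak B_\alpha}. \tag{8}$$

*Step 1: a quadratic equation for $G$.* Take as conjugate operator the complex coordinate, $f(\gamma)=\gamma0\in\mathbb D\subset\mathbb C$. For $a,b\in\mathbb D$, the Euclidean distance is
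$$|a-b|=\frac{\sinh(d(a,b)/2)}{\cosh(d(0,a)/2)\,\cosh(d(0,b)/2)}. \tag{9}$$
Let $C_j$ be the part of $[H,f]$ with rows in $\{j\le|x|<j+1\}$. It has $O(e^j)$ nonzero entries, each $O(e^{-j})$ by (9). Thus $\|C_j\|_2\le Ce^{-j/2}$.

For each $\gamma\ne1$, choose $\gamma_*\in\Gamma$ such that $\gamma_*0$ lies within a fixed distance $D$ of the midpoint of the geodesic from $0$ to $\gamma0$. Put $(a_\gamma,b_\gamma)=(\gamma_*^{-1}\gamma,\gamma_*^{-1})$. This pair represents the orbit of $(\gamma,1)$, and $|a_\gamma|,|b_\gamma|\le|\gamma|/2+D$. By (9), $|f(a_\gamma)-f(b_\gamma)|$ is bounded below by a positive constant.

Let $\mathcal Q(S,T)$ be the periodic kernel with zero diagonal blocks and with
$$\mathcal Q(S,T)(a_\gamma,b_\gamma)=\frac{\sum_{j\ge0}(SC_jT)(a_\gamma,b_\gamma)}{f(a_\gamma)-f(b_\gamma)} .$$
The pairs $(a_\gamma,b_\gamma)$ with $|\gamma|\le n$ are distinct, and both of their entries have length at most $n'=n/2+D$. So (8) gives
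$$\begin{aligned}
[\mathbf 1_{B_n}\mathcal Q(S,T)]&\le C\sum_j\|\mathbf 1_{B_{n'}}SC_jT\mathbf 1_{B_{n'}}\|_2\\
&\le C\sum_j(1+j)^{2s}e^{-j/2}e^{(\alpha+\alpha')(n/2+j)}\|S\|_{\mathfrak B_\alpha}\|T\|_{\mathfrak B_{\alpha'}} .
\end{aligned}$$
Hence
$$\mathcal Q:\mathfrak B_\alpha\times\mathfrak B_{\alpha'}\to\mathfrak B_{(\alpha+\alpha')/2}\quad\text{is bounded if }\alpha+\alpha'<\tfrac12. \tag{10}$$
Write $T^{\rm d}$ for the block-diagonal part of $T$. The commutator identity $G[H,f]G=fG-Gf$ now reads
$$G(z)=G(z)^{\rm d}+\mathcal Q(G(z),G(z)),\qquad z\in\mathbb C_+ .$$

*Step 2: the equation is Fredholm.* Put $\mathfrak B=\mathfrak B_{1/5}$ and $\mathfrak B'=\mathfrak B_{1/10}$. The map
$$\Psi_0(T)=T-T^{\rm d}-\mathcal Q(T,T)$$
is holomorphic on $\mathfrak B$. If $T\in\mathfrak B'$, then by (10) the operators $\mathcal Q(T,\cdot)$ and $\mathcal Q(\cdot,T)$ map $\mathfrak B$ boundedly into $\mathfrak B_{3/20}$. So the derivative $\Psi_0'(T)$ is the identity plus a compact operator on $\mathfrak B$.

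The map $z\mapsto G(z)\in\mathfrak B'$ is holomorphic on $\mathbb C_+$. Choose $z_0\in\mathbb C_+$ so large that $H-z_0$ is invertible on $\mathfrak B$. Since $\Psi_0'(G(z_0))$ has index zero, there is a finite-rank operator $\Lambda$ on $\mathfrak B$ such that $\Psi_0'(G(z_0))+\Lambda(H-z_0)$ is invertible. Define
$$\Psi(z,T)=\Psi_0(T)+\Lambda\big((H-z)T-I\big).$$
Then $\Psi(z,G(z))=0$. By the analytic Fredholm theorem, $\partial_T\Psi(z,G(z))$ is invertible for $z$ outside a discrete subset $\Sigma$ of $\mathbb C_+$. By the implicit function theorem, for $z\notin\Sigma$ the zero set of $\Psi$ near $(z,G(z))$ is exactly the graph of $G$.

*Step 3: passing to the real axis.* Choose $z_n\in\mathbb C_+\setminus\Sigma$ with $z_n\to E$. By hypothesis, $[\mathbf 1_{B_j}G(z_n)]\le C(1+j)^s$, so $G(z_n)$ is bounded in $\mathfrak B'$. A subsequence converges in $\mathfrak B$ to some $T_0\in\mathfrak B'$.

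The derivative $\partial_T\Psi(E,T_0)$ is Fredholm. By Lyapunov–Schmidt reduction, the zero set of $\Psi$ near $(E,T_0)$ is an analytic subset of a finite-dimensional complex submanifold of $\mathbb C\times\mathfrak B$.

A germ of an analytic set has finitely many irreducible components. Each has pure dimension, and each one-dimensional component is parametrized holomorphically and homeomorphically by a disc [Ch, §§5–6]. By Step 2, our set has dimension one at every point $(z_n,G(z_n))$. So infinitely many of these points lie on a single one-dimensional component.

On this component $z$ is not constant. We may therefore parametrize it as $t\mapsto(E+t^k,T(t))$ for $|t|<t_0$, with $T$ holomorphic. Near a parameter corresponding to one of the $z_n$, Step 2 gives $T(t)=G(E+t^k)$. By the identity theorem, this equality holds on a whole sector of $\{|t|<t_0,\ \operatorname{Im}t^k>0\}$. The map $t\mapsto E+t^k$ sends that sector bijectively onto an upper half-disc. ∎

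## 8. Proofs of the main results

*Proof of Theorem 1.* Pass to a torsion-free subgroup of finite index, and let $\mathcal T$ be the finite set of Proposition 11. Its definition does not involve $s$.

If (a) failed, there would be $z_n$ with $\operatorname{dist}(z_n,\mathcal T)\ge\varepsilon$ and $\|WG(z_n)W\|\to\infty$. These points must approach the spectrum, so a subsequence converges to a real $E\notin\mathcal T$. This contradicts Proposition 5.

By (a) and Stieltjes inversion, the spectral measure $\mu_x$ of each $\delta_x$ is absolutely continuous on $\mathbb R\setminus\mathcal T$. The vectors $\delta_x$ span a dense subspace, so (b) follows.

The expansion in (c) is Proposition 12. The spectrum is the support of $\mu=\sum_{x\in X_0}\mu_x$. Near $E\notin\mathcal T$, the density of $\mu$ is
$$\lambda\mapsto\frac1\pi\sum_{x\in X_0}\operatorname{Im}G(\lambda+i0)(x,x).$$
It is continuous, and on each side of $E$ it is a convergent real power series in $|\lambda-E|^{1/k}$. So on each side, sufficiently close to $E$, it is real analytic and is either identically zero or nowhere zero. Compactness gives the last assertion of (c). ∎

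*Proof of Theorem 2.* It suffices to consider $\theta\in[0,2\pi]$. If the supremum were infinite, Proposition 5 and Remark 6 would produce a critical state in Setting B. This contradicts Proposition 10.

Proposition 12 therefore applies at every real $E$. The remaining assertions follow as in the proof of Theorem 1, with no exceptional set. The density of states is the density of $\mu_x$ for any vertex $x$, so its bound follows from the uniform resolvent bound. ∎

In particular, the Lebesgue measure of the spectrum of $H_\theta$ is bounded below uniformly in $\theta$. Also, as in [CGK], Kato's theory [RS, §XIII.7] shows that $\langle Q\rangle^{-s}$ is $H_\theta$-smooth. It also shows that $H_\theta+V$ is unitarily equivalent to $H_\theta$ for every real potential $V$ with $\sup_x\langle x\rangle^{2s}|V(x)|$ sufficiently small.

*Proof of Corollary 3.* Let the element act on $\ell^2(\Gamma)$ by right convolution. It is then periodic and of finite range, so Theorem 1 excludes singular continuous spectrum. Linnell [Li] proved that every nonzero element of the complex group algebra of a right-orderable group acts injectively on $\ell^2$. Orientable surface groups are orderable, so there are no eigenvalues. ∎
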